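\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Unique continuation in free probability]{Unique continuation for the free Ornstein--Uhlenbeck semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A nonzero finite sum of Wigner integrals is an injective operator, and so is a nonzero element of the group algebra of a free group. These are non-commutative versions of the fact that a polynomial cannot vanish on a set of positive measure. Their known proofs use the finiteness of the degree, and do not apply to infinite expansions.

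We prove the corresponding statement for analytic vectors. For every $t>0$, and for any number of variables, the free Ornstein--Uhlenbeck semigroup at time $t$ sends every nonzero square-integrable element to an injective operator. More generally, the kernel of a matrix of such elements has integer von Neumann dimension. The same holds for the Poisson semigroup of a free group, which extends Linnell's solution of the strong Atiyah conjecture for these groups. The proof rests on an inequality for the matrix Dyson equation whose constant does not depend on the size of the matrices.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
\label{sect:intro}

P.~Biane and R.~Speicher developed in the 1990s the analysis on Wigner space, that is, on the von Neumann algebra generated by a free semicircular family \cite{Biane,BS}. A square-integrable element of this algebra has a chaos expansion $f=\sum_{k\geq 0}f_k$, and the free Ornstein--Uhlenbeck semigroup acts on it by $P_tf=\sum_{k\geq 0}e^{-tk}f_k$. In the classical situation of a Gaussian measure on $\RR^d$, the function $P_tf$ is real analytic. It therefore has the unique continuation property: unless $f=0$, its zero set is negligible. In a von Neumann algebra, the zero set of a function becomes the kernel of an operator, and its measure becomes the von Neumann dimension. The problem of unique continuation is then to decide whether $P_tf$ can have a kernel.

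P.~Linnell proved that the kernel of a matrix over the group algebra of a free group has integer von Neumann dimension \cite{Linnell}. This is the strong Atiyah conjecture for free groups. D.~Shlyakhtenko and P.~Skoufranis obtained the analogous result for polynomials in semicircular variables \cite{SS}. More general variables, rational functions and quantitative bounds were treated in \cite{CS,MSW,MSY,BM}. The work closest to ours is due to T.~Mai \cite{Mai}, who answered a question of I.~Nourdin and G.~Peccati \cite{NP} by showing that a nonzero element with a {\it{finite}} chaos expansion is never a zero divisor. These results rely on an induction on the degree, or on the finite rank of a commutator. Neither is available for $P_tf$, whose expansion is infinite and whose coefficients need not be summable. To our knowledge the problem has remained open for such elements.

We solve it here, together with its matrix version. For every $t>0$ and every square matrix $(f_{ij})$ of square-integrable elements, we show in Theorem~\ref{thm:main} that
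$$
	\dim\ker\big(P_tf_{ij}\big)\in\ZZ .
$$
The number of semicircular variables may be infinite. In particular, $P_tf$ is injective when $f\neq0$, and its distribution has no atom when $f$ is self-adjoint and not constant. In Theorem~\ref{thm:group} we deduce that Linnell's theorem holds for all functions $a$ on a free group such that $\sum_g|a(g)|^2\rho^{2|g|}<\infty$ for some $\rho>1$. In both theorems, exponential decay cannot be replaced by a decay of order $e^{-k^\gamma}$ with $\gamma<1$.

The proof goes as follows. An analytic vector can be evaluated at elliptic variables, which are non-self-adjoint deformations of the semicircular ones. We show that the regularized Fuglede--Kadison determinant of this evaluation satisfies a differential inequality, in which neither the degree nor the number of variables occurs. A kernel of non-integer dimension is incompatible with that inequality.

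Several of our tools are classical. The reduction of polynomials to linear pencils and the matrix Dyson equation are used as in \cite{HT}; see \cite{CKMYZ} for a recent application of the Dyson equation to Brown measures. The normalization in Section~\ref{sect:Dyson} is borrowed from the stability analysis of O.~Ajanki, L.~Erd\H{o}s and T.~Kr\"uger \cite{AEK}. The subharmonicity of the logarithm of the determinant goes back to L.~Brown \cite{Brown}. The search for a good level set in Section~\ref{sect:integer} is modeled on Cheeger's inequality \cite{Cheeger} and on A.~Connes' tracial version of this argument \cite{Connes}. The relevant weight is not a trace in our case, and we work instead with the Neyman--Pearson projections of quantum hypothesis testing \cite{Helstrom}. The new ingredient is the resulting estimate, Theorem~\ref{thm:key}.

\medskip

Throughout, $\tau$ is the normalized trace of a finite von Neumann algebra, $\Tr$ is the unnormalized trace of matrices, and $\tr:=\Tr\otimes\tau$. We write $E:=\mathrm{id}\otimes\tau$ for the entrywise expectation. The nullity $\nul(F)\in[0,n]$ of an $n\times n$ matrix of operators is the value of $\tr$ on the projection onto its kernel. For scalar matrices, $\|\cdot\|_2$ is the Hilbert--Schmidt norm associated with $\Tr$.

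%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Analytic vectors and complex rotations}
\label{sect:analytic}

We start with some facts on Wigner space, for which we refer to \cite{BS,NS}. Let $H$ be the complexification of a real Hilbert space with orthonormal basis $(e_j)$, and let $(\cdot,\cdot)$ be the complex {\it{bilinear}} extension of the scalar product. The standard free semicircular variables $s_j=s(e_j)$ generate a von Neumann algebra $\mathcal M(H)$, and $h\mapsto s(h)$ is extended complex linearly. The space $L^2(\mathcal M(H))$ is identified with the full Fock space $\bigoplus_{k\geq0}H^{\otimes k}$ by the isometric Wigner integrals $I_k$. They are determined by $I_0(1)=1$, $I_1(h)=s(h)$ and
\begin{equation}
\label{wick}
	I_{k+2}(h\otimes h'\otimes\xi)=s(h)\,I_{k+1}(h'\otimes\xi)-(h,h')\,I_k(\xi).
\end{equation}
They satisfy Bo\.zejko's version of the Haagerup inequality \cite[Thm.~5.3.4]{BS},
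\begin{equation}
\label{haagerup}
	\|I_k(\xi)\|\leq(k+1)\|\xi\| .
\end{equation}

\begin{defn}
An element $f=\sum_kI_k(\xi_k)$ of $L^2(\mathcal M(H))$ is called an analytic vector if, for some $\rho>1$,
$$
	\|f\|_\rho^2:=\sum_{k\geq0}\rho^{2k}\|\xi_k\|^2<\infty .
$$
The set of analytic vectors is written $\mathcal A$.
\end{defn}

Thus $\mathcal A$ is the union of the ranges of the operators $P_t$, $t>0$. By (\ref{haagerup}) its elements are bounded. They form a $*$-algebra, since a product of integrals of orders $k$ and $l$ only involves orders at most $k+l$. Polynomials in finitely many of the $s_j$ are dense for each norm $\|\cdot\|_\rho$.

We regard $\mathcal M(H)$ as a subalgebra of $\mathcal M:=\mathcal M(H\oplus H)$, and we write $s_j'$ for the variables of the second copy of $H$. For $z\in\CC$, set $\iota_z(h):=(\cos z)h\oplus(\sin z)h$, and
$$
	x_j(z):=s_j\cos z+s_j'\sin z,\qquad f(z):=\sum_{k\geq0}I_k\big(\iota_z^{\otimes k}\xi_k\big).
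$$
Notice that $f(0)=f$.

\begin{lem}\label{lem:rotation}
Let $\|f\|_\rho<\infty$, and define $r_0>0$ by $\cosh 2r_0=\rho^2$.
\begin{enumerate}
\item The map $z\mapsto f(z)\in\mathcal M$ is holomorphic in the strip $|\im z|<r_0$. On each smaller strip, $\|f(z)\|\leq C\|f\|_\rho$ with $C$ independent of $f$.
\item If $f$ is a polynomial in the $s_j$, then $f(z)$ is the same polynomial in the $x_j(z)$, and $\|f(ir_0)\|_{L^2}=\|f\|_\rho$.
\item For real $t$ there is a trace preserving automorphism of $\mathcal M$, independent of $f$ and $z$, which sends $f(z)$ to $f(z+t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\iota_z$ is $(\cosh(2\im z))^{1/2}$ times an isometry. This gives the equality of norms in (2) and, together with (\ref{haagerup}) and the Cauchy--Schwarz inequality, assertion (1). Since $\iota_z$ preserves the bilinear form, the rest of (2) follows from (\ref{wick}). Finally, the rotation of $H\oplus H$ by the angle $t$ transforms $\iota_z$ into $\iota_{z+t}$, and induces the automorphism required in (3).
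\end{proof}

Let now $F$ be an $n\times n$ matrix whose entries have finite norm $\|\cdot\|_\rho$. We define $F(z)$ entrywise and set, for $\sigma\in\RR$ and $|r|<r_0$,
\begin{equation}
\label{Lambda}
	\Lambda(\sigma,r):=\tr\log\big(e^\sigma+F(ir)^*F(ir)\big).
\end{equation}
This function is smooth, and its partial derivatives are denoted by subscripts. By the spectral theorem, $\Lambda_\sigma$ is a non-decreasing function of $\sigma$ with values in $[0,n]$, and
\begin{equation}
\label{limit}
	\lim_{\sigma\to-\infty}\Lambda_\sigma(\sigma,r)=\lim_{\sigma\to-\infty}\frac{\Lambda(\sigma,r)}{\sigma}=\nul F(ir).
\end{equation}

\begin{lem}\label{lem:convex}
The function $r\mapsto\nul F(ir)$ is continuous on $(-r_0,r_0)$. For each $r$ in this interval there is a constant $C$ such that $\Lambda_r(\sigma,r)\leq C(1+|\sigma|)$ for all $\sigma\leq0$.
\end{lem}

\begin{proof}
Let $K(z)$ be the column with the two blocks $e^{\sigma/2}$ and $F(z)$, and let $M:=K^*K$. Since $KM^{-1}K^*$ is a projection,
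$$
	\partial_{\bar z}\partial_z\tr\log M=\tr\big(M^{-1}K'^*(1-KM^{-1}K^*)K'\big)\geq0 .
$$
By Lemma~\ref{lem:rotation}, $\tr\log M$ depends only on $\im z$. Hence $\Lambda$ is convex in $r$. By (\ref{limit}), $\nul F(ir)$ is then a finite concave function on an open interval, so it is continuous. Next, fix $r'\in(r,r_0)$. For $\sigma\leq 0$ we have $\Lambda(\sigma,r)\geq n\sigma$ and $\Lambda(\sigma,r')\leq\Lambda(0,r')$. Convexity gives $(r'-r)\Lambda_r(\sigma,r)\leq\Lambda(0,r')+n|\sigma|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Level sets of matrices}
\label{sect:levels}

This section contains two lemmas on scalar matrices. Fix a positive definite matrix $W$. For a Hermitian matrix $a$ of the same size and $\theta\in\RR$, let
\begin{equation}
\label{phi}
	\phi_a(\theta):=\Tr(a-\theta W)_+=\max_{0\leq y\leq1}\Tr y(a-\theta W).
\end{equation}
The maximum is attained at the spectral projection of $a-\theta W$ for $(0,\infty)$, which we call the {\it{level projection}} of $a$ at $\theta$. Formula (\ref{phi}) shows that $\phi_a(\theta)$ is convex in $(a,\theta)$. It also shows that $\phi_a(\theta)\leq\Tr c$ whenever $c\geq0$ and $a-\theta W\leq c$.

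For $\eta>0$ we write $\delta_\eta\phi(\theta):=\phi(\theta+\eta)+\phi(\theta-\eta)-2\phi(\theta)$. The slope of $\phi_a$ increases from $-\Tr W$ to $0$, so that
\begin{equation}
\label{average}
	\delta_\eta\phi_a\geq0,\qquad\int_\RR\delta_\eta\phi_a(\theta)\,d\theta=\eta^2\Tr W .
\end{equation}
At a level where this second difference is small, an approximate maximizer in (\ref{phi}) is close to the exact one.

\begin{lem}\label{lem:level}
Let $\chi$ be the level projection of $a$ at $\theta$, and let $\nu\geq0$, $\eta>0$.
\begin{enumerate}
\item If a projection $q$ satisfies $\Tr q(a-\theta W)\geq\phi_a(\theta)-\nu$, then
$$
	\eta\Tr W(q-\chi)^2\leq\nu+\delta_\eta\phi_a(\theta).
$$
\item If an affine function $\ell$ of slope $\ell'$ satisfies $\ell(\theta\pm\eta)\leq\phi_a(\theta\pm\eta)$ and $\ell(\theta)\geq\phi_a(\theta)-\nu$, then
$$
	\eta\,|\ell'+\Tr\chi W|\leq\nu+\delta_\eta\phi_a(\theta).
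$$
\end{enumerate}
\end{lem}

\begin{proof}
Set $y_+:=\chi+(1-\chi)q(1-\chi)$ and $y_-:=\chi q\chi$. These matrices lie between $0$ and $1$, and $y_+-y_-=(q-\chi)^2$. Since $\chi$ commutes with $a-\theta W$,
$$
	\Tr(y_++y_-)(a-\theta W)=\Tr(\chi+q)(a-\theta W)\geq2\phi_a(\theta)-\nu .
$$
Inserting $y_\pm$ in (\ref{phi}) at the level $\theta\mp\eta$ and adding, we get (1).

For (2), let $\ell_0(t):=\Tr\chi(a-tW)$. Then $\ell_0\leq\phi_a$, with equality at $\theta$. For both choices of the sign,
$$
	\phi_a(\theta+\eta)+\phi_a(\theta-\eta)\geq\ell(\theta\pm\eta)+\ell_0(\theta\mp\eta)
	\geq2\phi_a(\theta)-\nu\pm\eta(\ell'+\Tr\chi W). \qedhere
$$
\end{proof}

From now on matrices of size $2N$ are divided into four blocks of size $N$, and $J:=\diag(1_N,-1_N)$. A matrix is {\it{even}} if it commutes with $J$, and {\it{odd}} if it anticommutes with $J$. The even part of $Y$ is $Y^\ev:=(Y+JYJ)/2$, and its two diagonal blocks are written $Y_1$ and $Y_2$.

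Integers enter through the next lemma. It is a weighted form of the familiar fact that the product of two almost commuting projections has almost integer trace; compare with \cite{ASS,Kadison}.

\begin{lem}\label{lem:index}
Let $u$ be a unitary matrix with $JuJ=u^*$, and set $W:=(1+\re u^2)/2$. If $\chi$ and $\chi'$ are even projections, then
$$
	\dist\big(\Tr\chi W^2J,\ZZ\big)\leq200\,\Tr W(u^*\chi u-\chi')^2 .
$$
\end{lem}

\begin{proof}
Write $U:=u^2$ and $\varepsilon^2:=\Tr W(u^*\chi u-\chi')^2$. The matrix $W$ commutes with $u$ and $J$, the matrix $\im U$ is odd, and $uJu^*=UJ$. Therefore $[\chi,U]J=u\,[u^*\chi u-\chi',J]\,u^*$, and
\begin{equation}
\label{commU}
	\|W^{1/2}[\chi,U]\|_2\leq2\varepsilon,\qquad\|[\chi,U]W^{1/2}\|_2\leq2\varepsilon .
\end{equation}
To remove the weights we introduce
$$
	V:=2W^2-1+i\,h\,\im U,\qquad h:=(W+W^2)^{1/2}.
$$
From $(\im U)^2=4W(1-W)$ we see that $V$ is unitary. Moreover $JVJ=V^*$.

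Diagonalize $U$, with eigenvalues $U_k=e^{2i\alpha_k}$, $|\alpha_k|\leq\pi/2$. The corresponding eigenvalues of $W$, $h$, $V$ are written $W_k=\cos^2\alpha_k$, $h_k$, $V_k$. Fix $k,l$, and set $c:=\max(\cos\alpha_k,\cos\alpha_l)$ and $d:=|U_k-U_l|=2|\sin(\alpha_k-\alpha_l)|$. We have
$$
	|W_k-W_l|=|\sin(\alpha_k+\alpha_l)\sin(\alpha_k-\alpha_l)|\leq\min(cd,d/2).
$$
It follows that $2|W_k^2-W_l^2|\leq2cd$ and $|h_k^2-h_l^2|\leq3cd$. Since $h_k\leq\sqrt2\,c$ and $|\im U_l|\leq2h_l$,
$$
	|V_k-V_l|\leq2cd+h_kd+2h_l|h_k-h_l|\leq(2+\sqrt2+6)\,cd\leq10\,cd .
$$
As $c^2\leq W_k+W_l$, summation over the entries of $\chi$ in this basis and (\ref{commU}) give $\|[\chi,V]\|_2^2\leq800\,\varepsilon^2$.

Now $VJ$ is a self-adjoint unitary, so $p:=(1+VJ)/2$ is a projection. Because $\chi$ is even,
$$
	\Tr\chi p=\Tr\chi_2+\Tr\chi W^2J,
$$
and $\Tr\chi_2$ is an integer. The eigenvalues $\lambda_k$ of $\chi p\chi$ lie in $[0,1]$, whence
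$$
	\dist(\Tr\chi p,\ZZ)\leq2\sum_k\lambda_k(1-\lambda_k)=\|[\chi,p]\|_2^2=\tfrac14\|[\chi,V]\|_2^2\leq200\,\varepsilon^2. \qedhere
$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Dyson equation and its linearization}
\label{sect:Dyson}

Fix $r>0$, and consider the elliptic variables $x_j:=x_j(ir)=s_j\cosh r+is_j'\sinh r$. Their distance from self-adjointness is measured by
$$
	\kappa:=\frac{\tau(x_j^2)}{\tau(x_j^*x_j)}=\frac1{\cosh2r}<1 .
$$
Let $L=A_0\otimes1+\sum_{j=1}^dA_j\otimes x_j$ be a linear pencil with coefficients in $M_N(\CC)$, and let $D_1,D_2\in M_N(\CC)$ be positive definite. We set
$$
	\bL(\sigma):=\begin{pmatrix}e^\sigma D_1&L\\-L^*&D_2\end{pmatrix},\qquad
	\bR(\sigma):=\bL(\sigma)^{-1},\qquad G(\sigma):=E\,\bR(\sigma).
$$
The inverse exists because $\re\bL$ is positive definite. Since $J\bL J=\bL^*$, we have $JGJ=G^*$. In particular $G^\ev=\re G=E[\bR^*(\re\bL)\bR]$ is positive definite.

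\begin{defn}\label{def:current}
The current, the conductance and the weight of $\bL(\sigma)$ are, respectively,
$$
	\beta:=e^\sigma\Tr D_1G_1,\qquad m:=\frac{d\beta}{d\sigma},\qquad
	w:=2\beta+\frac2\kappa\sum_{j=1}^d\Tr G_1A_jG_2A_j^* .
$$
\end{defn}

With $K:=e^{-\sigma/2}D_1^{-1/2}LD_2^{-1/2}$, block inversion shows that $\beta=\tr(1+KK^*)^{-1}$. Hence $m\geq0$. As $KK^*$ and $K^*K$ have the same distribution, we also get
\begin{equation}
\label{conservation}
	\beta=\tr(1+K^*K)^{-1}=\Tr D_2G_2 .
\end{equation}

Let us recall how $G$ is computed. We write $\bL=Z\otimes1+\sum_\alpha B_\alpha\otimes s_\alpha$, where $s_\alpha$ runs over the $s_j$ and the $s_j'$. Their coefficients are the odd skew-adjoint matrices
$$
	B_j=\cosh r\begin{pmatrix}0&A_j\\-A_j^*&0\end{pmatrix},\qquad
	B_j'=i\sinh r\begin{pmatrix}0&A_j\\A_j^*&0\end{pmatrix}.
$$
Isolating the block of the first letter in the free moment--cumulant formula gives a recursion for the moments (see \cite{NS}, and \cite[Sect.~5]{EP} for its form as a fixed point equation). For a semicircular family it reads
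$$
	\tau(s_\alpha s_{\alpha_1}\cdots s_{\alpha_k})
	=\sum_{l:\,\alpha_l=\alpha}\tau(s_{\alpha_1}\cdots s_{\alpha_{l-1}})\,\tau(s_{\alpha_{l+1}}\cdots s_{\alpha_k}).
$$
We apply it to the Neumann series of $(\bL+t)^{-1}$ for large $t$, and continue analytically to $t=0$. This yields
\begin{equation}
\label{SD}
	E[(1\otimes s_\alpha)\bR]=-GB_\alpha G .
\end{equation}
The identity $E[\bL\bR]=1$ then becomes the Dyson equation
\begin{equation}
\label{dyson}
	G^{-1}=Z+\mathcal S(G),\qquad\mathcal S(Y):=\sum_\alpha B_\alpha YB_\alpha^* .
\end{equation}
The contributions of $B_j$ and $B_j'$ to $\mathcal S(Y)$ have the same sign on the even part of $Y$, and opposite signs on its odd part. Consequently
\begin{equation}
\label{damping}
	\mathcal S(Y)=\mathcal S_0\big(\kappa Y+(1-\kappa)Y^\ev\big),\qquad
	\mathcal S_0(Y):=\frac{\cosh2r}{\cosh^2r}\sum_{j=1}^dB_jYB_j^* .
\end{equation}
The map $\mathcal S_0$ is positive and symmetric with respect to $\Tr$. It preserves parity and exchanges the two diagonal blocks.

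We now study these equations at one value of $\sigma$. After absorbing $e^\sigma$ into $D_1$, we may take $\sigma=0$. If $g$ is a fixed even positive definite matrix, then $g\bL g$ has the same form as $\bL$, and the same current, conductance and weight. Choosing $g=(G(0)^\ev)^{1/2}$, we may therefore assume that
$$
	G(0)=1+T,\qquad T\text{ odd},\quad T^*=-T .
$$
We say in this case that $\bL$ is {\it{normalized}}, and we set
$$
	W:=(1-T^2)^{-1},\qquad u:=W^{1/2}(1-T),\qquad\Psi(Y):=\mathcal S_0(W^{-1/2}YW^{-1/2}),
$$
as well as $D:=\diag(D_1,D_2)$ and $\dot D:=\diag(D_1,0)$. Then $W$ is even and positive definite, $u$ is unitary, and $G(0)^{-1}=W^{1/2}u$. Furthermore, $JuJ=u^*$ and $\re u^2=2W-1$, as required in Lemma~\ref{lem:index}.

\begin{prop}\label{prop:linear}
Assume that $\bL$ is normalized. At $\sigma=0$ we have $\beta=\Tr D_1$, $w=\Tr W$, and, for every $Y$,
\begin{equation}
\label{stationary}
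	W=D+\Psi(W),\qquad\Tr\Psi(Y)=\Tr Y-\Tr DW^{-1/2}YW^{-1/2}.
\end{equation}
Moreover, there is a Hermitian matrix $a$ which solves the linear fixed point equation
\begin{equation}
\label{fixed}
	u^*au=\kappa b+(1-\kappa)b^\ev,\qquad\text{where }\ b:=\dot D+\Psi(a),
\end{equation}
and which satisfies
\begin{equation}
\label{boundary}
	\Tr\dot DW^{-1/2}aW^{-1/2}=\beta-m .
\end{equation}
\end{prop}

\begin{proof}
The even part of (\ref{dyson}) is $W=D+\mathcal S_0(1)$. This gives the first identity in (\ref{stationary}) and, by the symmetry of $\mathcal S_0$, the second one. Its trace is $\Tr W=w$, because $\Tr D_1=\Tr D_2=\beta$ by (\ref{conservation}).

Let $X:=-JG'(0)$. This matrix is Hermitian, since $G'(0)^*=JG'(0)J$. We differentiate (\ref{dyson}) and multiply on the left by $J$. Using $JG^{-1}=(G^*)^{-1}J$ and $JB_\alpha=-B_\alpha J$, we find
$$
	(G^*)^{-1}XG^{-1}=\dot D+\mathcal S(X)\qquad\text{at }\sigma=0 .
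$$
By (\ref{damping}), this is (\ref{fixed}) for $a:=W^{1/2}XW^{1/2}$. Finally, differentiation of the definition of $\beta$ gives $m=\beta-\Tr D_1X_1$, which is (\ref{boundary}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Almost integer currents}
\label{sect:integer}

Consider first a constant pencil $L=A_0$. The current is then a sum of terms $\beta_k=e^\sigma/(e^\sigma+\lambda_k)$ with $\lambda_k\geq0$, and $m=\sum_k\beta_k(1-\beta_k)$. Therefore $\dist(\beta,\ZZ)\leq2m$: the current can vary slowly only when it is near an integer. The same principle holds for all pencils, in the following form. Notice that $N$ and $d$ do not appear in it.

\begin{thm}\label{thm:key}
For every pencil $L$, all positive definite $D_1,D_2$ and every $\sigma$,
$$
	\dist(\beta,\ZZ)\leq\frac{804}{1-\kappa}\,\sqrt{m\,w}.
$$
\end{thm}

\begin{proof}
We assume that $\sigma=0$ and that $\bL$ is normalized, and we take $a,b$ from Proposition~\ref{prop:linear}. The functions (\ref{phi}) are formed with the weight $W$, and with the weights $W_1,W_2$ for the diagonal blocks. Thus $\phi_{a^\ev}=\phi_{a_1}+\phi_{a_2}$, and similarly for $b$. We set $\nu:=m/(1-\kappa)^2$.

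\smallskip

{\it{Step 1: comparison of $a$ and $b$.}} We claim that, for $0\leq\theta\leq1$,
\begin{align}
	\phi_b(\theta)&\leq\phi_a(\theta)+m,\label{E0}\\
	\phi_{b_1}(\theta)&\leq\phi_{a_2}(\theta)+(1-\theta)\beta,\label{E1}\\
	\phi_{b_2}(\theta)&\leq\phi_{a_1}(\theta)-(1-\theta)\beta+m.\label{E2}
\end{align}
Indeed, (\ref{stationary}) gives
\begin{equation}
\label{shift}
	b-\theta W=\dot D-\theta D+\Psi(a-\theta W).
\end{equation}
Let $c:=(a-\theta W)_+$. The right-hand side of (\ref{shift}) is dominated by the positive matrix $(1-\theta)\dot D+\Psi(c)$. Since $D\geq\dot D\geq0$, $c\geq0$ and $c\geq a-\theta W$, formulas (\ref{stationary}) and (\ref{boundary}) yield
\begin{equation}
\label{loss}
	\Tr\Psi(c)\leq\Tr c-\Tr\dot DW^{-1/2}(a-\theta W)W^{-1/2}=\Tr c-(1-\theta)\beta+m .
\end{equation}
This proves (\ref{E0}). The second diagonal block of (\ref{shift}) is dominated by $\Psi(c)$, where now $c:=\diag((a_1-\theta W_1)_+,0)$. As $\dot D$ is supported in the first block, (\ref{loss}) holds for this $c$ too, and (\ref{E2}) follows. The first diagonal block of (\ref{shift}) is dominated by $(1-\theta)\dot D+\Psi(c)$ with $c:=\diag(0,(a_2-\theta W_2)_+)$. Since $\Tr\Psi(c)\leq\Tr c$, we obtain (\ref{E1}).

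Adding (\ref{E1}) and (\ref{E2}) gives
\begin{equation}
\label{E3}
	\phi_{b^\ev}\leq\phi_{a^\ev}+m\qquad\text{on }[0,1].
\end{equation}
Since $u$ commutes with $W$, we have $\phi_{u^*au}=\phi_a$. From (\ref{fixed}), convexity, (\ref{E0}) and (\ref{E3}) we deduce $\phi_a\leq\kappa\phi_a+(1-\kappa)\phi_{a^\ev}+m$. Using (\ref{E0}) once more, we arrive at
\begin{equation}
\label{E4}
	\phi_b\leq\phi_{a^\ev}+m+\frac m{1-\kappa}\qquad\text{on }[0,1].
\end{equation}

\smallskip

{\it{Step 2: choice of a level.}} Let $0<\eta\leq1/4$. By (\ref{average}) there is $\theta\in[1/4,3/4]$ such that
\begin{equation}
\label{goodlevel}
	\delta_\eta\phi_{a_2}(\theta)+\delta_\eta\phi_{b^\ev}(\theta)\leq4\eta^2w .
\end{equation}
Let $\chi$ and $\chi'$ be the level projections at $\theta$ of $a^\ev$ and $b^\ev$, respectively. Both are even. Set $q:=u^*\chi u$. By (\ref{fixed}),
$$
	\phi_{a^\ev}(\theta)=\Tr\chi(a-\theta W)=\kappa\Tr q(b-\theta W)+(1-\kappa)\Tr q(b^\ev-\theta W).
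$$
The first trace on the right is at most $\phi_b(\theta)$, which we bound by (\ref{E4}). Since $\frac\kappa{1-\kappa}\big(m+\frac m{1-\kappa}\big)=\nu-m$, we get
\begin{equation}
\label{almost}
	\Tr q(b^\ev-\theta W)\geq\phi_{a^\ev}(\theta)+m-\nu .
\end{equation}

\smallskip

{\it{Step 3: an almost integer.}} By (\ref{E3}) and (\ref{almost}), the first part of Lemma~\ref{lem:level} applies to $b^\ev$ and $q$. With (\ref{goodlevel}) it gives $\Tr W(q-\chi')^2\leq\nu/\eta+4\eta w$. Lemma~\ref{lem:index} then shows that
\begin{equation}
\label{half1}
	\dist\big(\Tr\chi W^2J,\ZZ\big)\leq200\,(\nu/\eta+4\eta w).
\end{equation}

\smallskip

{\it{Step 4: identification with the current.}} The diagonal blocks $q_1,q_2$ of $q$ lie between $0$ and $1$. Consider the affine function
$$
	\ell(t):=\Tr q_1(b_1-tW_1)-(1-t)\beta .
$$
By (\ref{E1}), $\ell\leq\phi_{a_2}$ on $[0,1]$. On the other hand, $\Tr q_2(b_2-\theta W_2)$ is bounded by the right-hand side of (\ref{E2}). Subtracting this bound from (\ref{almost}), we find $\ell(\theta)\geq\phi_{a_2}(\theta)-\nu$. The second part of Lemma~\ref{lem:level}, applied to $a_2$ and its level projection $\chi_2$, gives
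\begin{equation}
\label{half2}
	\big|\beta-\Tr q_1W_1+\Tr\chi_2W_2\big|\leq\nu/\eta+4\eta w .
\end{equation}
Now $uJu^*=u^2J$, and the even part of $(1+u^2)/2$ is $W$. Therefore
$$
	\Tr q_1W_1-\Tr\chi_2W_2=\Tr\chi W\Big(\frac{1+u^2J}2-\frac{1-J}2\Big)=\Tr\chi W^2J .
$$

Combining (\ref{half1}) and (\ref{half2}), we obtain $\dist(\beta,\ZZ)\leq201\,(\nu/\eta+4\eta w)$ for every $\eta\in(0,1/4]$. If $\nu\leq w/4$, the infimum of the right-hand side is $804\sqrt{\nu w}$. If $\nu>w/4$, then $\dist(\beta,\ZZ)\leq\beta\leq w/2\leq\sqrt{\nu w}$. In both cases the theorem follows.
\end{proof}

The bound degenerates at $\kappa=1$, that is, for semicircular variables. This is the reason for the complex rotation of Section~\ref{sect:analytic}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Unique continuation on Wigner space}
\label{sect:main}

When a pencil linearizes a polynomial, the three quantities of Definition~\ref{def:current} can be read off the function (\ref{Lambda}). The pencil then disappears from Theorem~\ref{thm:key}, and we can pass to infinite expansions.

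\begin{prop}\label{prop:PDE}
Let $F$ be an $n\times n$ matrix whose entries have finite norm $\|\cdot\|_\rho$, where $\rho^2=\cosh2r_0$. For $0<r<r_0$, $\kappa=1/\cosh2r$ and every $\sigma\in\RR$,
\begin{equation}
\label{PDE}
	\dist(\Lambda_\sigma,\ZZ)^2\leq\frac{804^2}{(1-\kappa)^2}\;\Lambda_{\sigma\sigma}\,\big(2\Lambda_\sigma+\coth(2r)\,\Lambda_r\big).
\end{equation}
\end{prop}

\begin{proof}
Approximate the entries of $F$ by polynomials in the norm $\|\cdot\|_\rho$. By Lemma~\ref{lem:rotation} and Cauchy's estimates, $F(z)$ and $F'(z)$ are approximated in operator norm. Every term of (\ref{PDE}) converges, so we may assume that $F$ is a polynomial. We abbreviate $F(ir)$ to $F$.

We can write $F=-vQ^{-1}v'$, where $v,v'$ are rectangular scalar matrices, and $Q$ is a triangular pencil in the $x_j$ with all diagonal entries equal to $1$. Indeed, a monomial $x_{j_1}\cdots x_{j_k}$ is the upper right entry of the inverse of the unipotent matrix with superdiagonal $-x_{j_1},\ldots,-x_{j_k}$, and one takes a direct sum of such matrices. Set
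$$
	L:=\begin{pmatrix}0&v\\v'&Q\end{pmatrix},\qquad D_1=D_2:=\diag(1_n,\varepsilon1_{N-n}).
$$
The matrix $\bL$ is still invertible for $\varepsilon=0$. In fact, elimination of the invertible blocks $Q$ and $-Q^*$ leaves the Schur complement
\begin{equation}
\label{schur}
	\begin{pmatrix}e^\sigma&F\\-F^*&1\end{pmatrix}.
\end{equation}
Hence $\beta$, $m$ and $w$ are continuous at $\varepsilon=0$, and both Theorem~\ref{thm:key} and (\ref{SD}) remain true there. We take $\varepsilon=0$ from now on. Inverting (\ref{schur}) gives
$$
	\beta=\tr e^\sigma(e^\sigma+FF^*)^{-1}=\Lambda_\sigma,\qquad m=\Lambda_{\sigma\sigma}.
$$

It remains to compute $w$. On invertible operators, the logarithm $\tr\log|Y|$ of the Fuglede--Kadison determinant is additive, vanishes on unipotent triangular matrices, and has differential $\re\tr(dY\,Y^{-1})$ \cite{FK}. By (\ref{schur}), it follows that $\tr\log|\bL|=\Lambda$. We have $\partial_rB_j=\tanh(r)B_j$ and $\partial_rB_j'=\coth(r)B_j'$, whereas $Z$ does not depend on $r$. Thus (\ref{SD}) yields
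\begin{align*}
	\Lambda_r&=\re\sum_{j=1}^d\Tr\big(\tanh(r)B_jGB_j^*G+\coth(r)B_j'GB_j'^*G\big)\\
	&=2\sinh(2r)\sum_{j=1}^d\Tr G_1A_jG_2A_j^*,
\end{align*}
the contributions of the odd part of $G$ cancelling each other. Therefore $w=2\Lambda_\sigma+\coth(2r)\Lambda_r$, and (\ref{PDE}) is Theorem~\ref{thm:key}.
\end{proof}

\begin{thm}\label{thm:main}
Every square matrix $F$ of analytic vectors has integer nullity.
\end{thm}

\begin{proof}
Choose $\rho>1$ which is suitable for all the entries, define $r_0$ as before, and fix $0<r<r_0$. Suppose that $\nul F(ir)$ is not an integer. By (\ref{limit}), the left-hand side of (\ref{PDE}) has a positive limit as $\sigma\to-\infty$. By Lemma~\ref{lem:convex}, the last factor on the right is at most $C(1+|\sigma|)$. Hence there is $c>0$ such that
$$
	\Lambda_{\sigma\sigma}(\sigma,r)\geq\frac c{|\sigma|}
$$
for all sufficiently negative $\sigma$. The integral of the right-hand side diverges, which contradicts $0\leq\Lambda_\sigma\leq n$.

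So $\nul F(ir)$ is an integer for every $r\in(0,r_0)$. By Lemma~\ref{lem:convex} it tends to $\nul F$ as $r\to0$.
\end{proof}

\begin{cor}\label{cor:uc}
Let $t>0$ and $f\in L^2(\mathcal M(H))$.
\begin{enumerate}
\item If $f\neq0$, then $P_tf$ is injective and has dense range.
\item If $f$ is self-adjoint and not constant, the distribution of $P_tf$ has no atom.
\item The algebra $\mathcal A$ has no zero divisors, and its rational closure in the algebra of operators affiliated with $\mathcal M(H)$ is a skew field.
\end{enumerate}
\end{cor}

\begin{proof}
A nonzero element of $\mathcal A$ has nullity less than $1$, hence equal to $0$. Applying this to $P_tf$, to its adjoint and to $P_tf-\lambda$, $\lambda\in\RR$, we get (1) and (2), and the first half of (3).

For the second half we argue as in \cite{Linnell}. The rational closure is the ring of all elements $y=vQ^{-1}v'$, where $v$ is a scalar row, $v'$ is a scalar column, and $Q$ is a matrix over $\mathcal A$ which is invertible as an affiliated operator. The nullity of $y$ equals that of $\left(\begin{smallmatrix}0&v\\v'&Q\end{smallmatrix}\right)$, which is an integer. If $y\neq0$, this matrix is therefore invertible, and $-y^{-1}$ is the upper left entry of its inverse.
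\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Free groups and the Poisson semigroup}
\label{sect:groups}

Let $\Gamma$ be a free group on an arbitrary family of generators $(g_j)$, and let $|g|$ denote the word length. Recall from \cite{Haagerup} that the Poisson semigroup multiplies a function $a\in\ell^2(\Gamma)$ by $e^{-t|g|}$. The union of its ranges for $t>0$ is the space $\mathcal A(\Gamma)$ of the functions such that
$$
	\sum_{g\in\Gamma}|a(g)|^2\rho^{2|g|}<\infty\qquad\text{for some }\rho>1 .
$$
By Haagerup's inequality they act as bounded convolution operators on $\ell^2(\Gamma)$. When $\Gamma$ is not abelian, they need not belong to $\ell^1(\Gamma)$.

\begin{thm}\label{thm:group}
Every square matrix over $\mathcal A(\Gamma)$ has integer nullity. In particular, $a*b\neq0$ whenever $a\in\mathcal A(\Gamma)$ and $b\in\ell^2(\Gamma)$ are nonzero.
\end{thm}

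\begin{proof}
We embed $\mathcal A(\Gamma)$ in $\mathcal A$. Take $H=\bigoplus_jH_j$, where $H_j$ has dimension two and carries the semicircular variables $s_{j,1},s_{j,2}$. The characteristic function of the semicircle law is $J_1(2\alpha)/\alpha$, with $J_1$ the Bessel function, and it has a zero $\alpha>0$. Set
$$
	v_j:=e^{i\alpha s_{j,1}}e^{i\alpha s_{j,2}} .
$$
A nonzero power of $v_j$ is an alternating product of centered free elements. So the $v_j$ are free Haar unitaries, and $g_j\mapsto v_j$ extends to a normal trace preserving embedding $\pi$ of the von Neumann algebra of $\Gamma$ in $\mathcal M(H)$. Such an embedding preserves nullities. By Theorem~\ref{thm:main}, it is enough to find, for each $\rho>1$, a number $\rho'>1$ such that
\begin{equation}
\label{embedding}
	\|\pi(a)\|_{\rho'}^2\leq\sum_{g\in\Gamma}|a(g)|^2\rho^{2|g|}
\end{equation}
for all finitely supported $a$.

We begin with one generator, whose index we omit. Let $v(z)$ be obtained from $v$ by substituting the $x(z)$ for the $s$. As $r\to0$, $v(ir)^{\pm1}$ tends to $v^{\pm1}$ in norm. By dominated convergence we can fix $r>0$ such that
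$$
	\sum_{k\neq0}\rho^{-2|k|}\,\|v(ir)^k-v^k\|^2\leq(1-\rho^{-1})^2 .
$$
Set $\rho':=(\cosh2r)^{1/2}$. Expanding the exponentials in power series, we see that the equality of norms in Lemma~\ref{lem:rotation} extends to Laurent polynomials in $v$. For a finitely supported sequence $(c_k)_{k\neq0}$ with $\sum|c_k|^2\rho^{2|k|}=1$, we thus obtain
\begin{equation}
\label{onegen}
	\Big\|\sum_{k\neq0}c_kv^k\Big\|_{\rho'}=\Big\|\sum_{k\neq0}c_kv(ir)^k\Big\|_{L^2}
	\leq\Big(\sum_{k\neq0}|c_k|^2\Big)^{1/2}+1-\rho^{-1}\leq1 .
\end{equation}

Let now $g=g_{j_1}^{k_1}\cdots g_{j_l}^{k_l}$, with distinct consecutive indices and nonzero exponents. In the Fock space, $\pi(g)$ is the tensor product of the centered vectors $v_{j_1}^{k_1},\ldots,v_{j_l}^{k_l}$, and the weight $\rho'^{\,k}$ of the $k$-th tensor power is multiplicative. On the functions supported by the words with a given sequence $(j_1,\ldots,j_l)$, the map $\pi$ is therefore a tensor product of $l$ copies of the Hilbert space contraction (\ref{onegen}). Different sequences give orthogonal subspaces on both sides of (\ref{embedding}), and this inequality follows.
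\end{proof}

Let us finally comment on the rate of decay. For every $\gamma<1$ there are nonzero functions on the circle, supported in an arbitrarily short arc, whose Fourier coefficients are $O(e^{-|k|^\gamma})$ \cite{Ingham}. Such a function has nullity strictly between $0$ and $1$. Theorem~\ref{thm:group} therefore fails for this decay, already on a cyclic subgroup. Antisymmetrizing, we may assume that the function is odd, say $\sum_{k\geq0}c_k\sin(k+1)\vartheta$. Since $I_k(e_1^{\otimes k})=\sin((k+1)\vartheta)/\sin\vartheta$ for $s_1=2\cos\vartheta$, the element $\sum_kc_kI_k(e_1^{\otimes k})$ shows that Theorem~\ref{thm:main} fails as well. Thus unique continuation holds for every exponential rate of decay of the chaos expansion, and for no stretched exponential rate. Our method does not cover the quasi-analytic rates which lie in between, because it requires a complex strip of positive width.

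%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
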